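\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rmk}{Remark}[section]
\let\p=\partial \let\g=\gamma \let\e=\varepsilon \let\ka=\kappa
\let\na=\nabla \let\vth=\vartheta \let\ls=\lesssim
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\newcommand{\bbT}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

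\title[Threshold $1/6$ for 2D Boussinesq equations]{The transition threshold of stratified Couette flow for 2D Boussinesq equations is $1/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Boussinesq equations on $\bbT\times\R$ near the stably stratified Couette flow, for Richardson number $\g^2>\frac14$ and any fixed Prandtl number. Let $\ka$ be the smaller of the viscosity and the thermal diffusivity. Perturbations of size $c\ka^{1/6}|\log\ka|^{-1}$ in a fixed, high Sobolev space are shown to stay small in $W^{1,\infty}$ and to undergo inviscid damping and enhanced dissipation. The best exponent previously known was $\frac13$. Conversely, we construct perturbations of size $C\ka^{1/6}|\log\ka|^{1/2}$ that overturn the density, so the exponent $\frac16$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the 2D Boussinesq equations on $\bbT\times\R$,
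\begin{equation}\label{B}
\left\{\begin{array}{l}
\p_t\mathbf v+\mathbf v\cdot\na\mathbf v+\na\pi=\nu\Delta\mathbf v-\rho e_2,\qquad \div\mathbf v=0,\\
\p_t\rho+\mathbf v\cdot\na\rho=\mu\Delta\rho,
\end{array}\right.
\end{equation}
for the velocity $\mathbf v$ and the density $\rho$ of a fluid with viscosity $\nu$ and thermal diffusivity $\mu$. The stratified Couette flow is the steady solution $\mathbf v_s=(y,0)$, $\rho_s=1-\g^2y$. We assume that its Richardson number satisfies the Miles--Howard condition $\g^2>\frac14$ \cite{Ho,Mi}. Write $\mathbf v=\mathbf v_s+u$ and $\rho=\rho_s+\g^2\theta$. Then $U=(u_1,u_2,\theta)$ solves
\begin{equation}\label{eq}
(\p_t+y\p_x+\cL)U+u\cdot\na U+(\na p,0)=0,\qquad \div u=0,\qquad U|_{t=0}=U_{in},
\end{equation}
where
\[
\cL U=\big(u_2-\nu\Delta u_1,\ \g^2\theta-\nu\Delta u_2,\ -u_2-\mu\Delta\theta\big).
\]
Like the 2D Navier--Stokes equations, \eqref{eq} is globally well posed in Sobolev spaces for fixed $\nu,\mu>0$. The issue is the behaviour of solutions as $\ka=\min\{\nu,\mu\}\to0$. In the formulation of \cite{BGM}, the transition threshold for a norm $\|\cdot\|$ is the exponent $\alpha$ such that
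\[
\|U_{in}\|\ll\ka^{\alpha}\ \Rightarrow\ \text{stability},\qquad
\|U_{in}\|\gg\ka^{\alpha}\ \Rightarrow\ \text{possible instability}.
\]

For a homogeneous fluid in Sobolev spaces, the bound $\alpha\le\frac12$ of \cite{BVW} was lowered to $\alpha\le\frac13$ in \cite{MZ,WZ}. With stratification the linear dynamics are different: $u_1$ and $\theta$ decay like $t^{-1/2}$, while the vorticity and $\na\theta$ grow like $t^{1/2}$ \cite{Ha,YL,BCD}. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} showed that, without dissipation, Gevrey perturbations of size $\e$ behave in this way for $t\ll\e^{-2}$. They conjectured that overturning follows.

For \eqref{eq} in Sobolev spaces, Zhai and Zhao \cite{ZZ} proved $\alpha\le\frac12$. The bound $\alpha\le\frac13$ is due to Knobel \cite{Kn} for $\nu=\mu$, and to Ren and Wei \cite{RW} for data in $H^{2+}$ under the condition $\nu+\mu<4\g\sqrt{\nu\mu}$. To our knowledge it has not been improved, and a heuristic analysis of echoes in \cite{Kn} suggests that it is optimal. We show that the threshold is in fact $\frac16$.

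Let $f_0=P_0f$ be the average of $f$ in $x$, and let $f_{\neq}=f-f_0$. Our stability result is the following.

\begin{theorem}\label{th1}
There is an absolute integer $N$ with the following property. For all $\g>\frac12$ and $\Lambda\ge1$ there are $c,C,\ka_0>0$ such that, if $\ka\le\ka_0$, $\max\{\nu,\mu\}\le\Lambda\ka$ and
\[
\e:=\|U_{in}\|_{H^N}\le c\,\ka^{1/6}|\log\ka|^{-1},
\]
then the solution of \eqref{eq} satisfies, for all $t\ge0$:

(1) the global stability estimate
\begin{equation}\label{s1}
\|U_0(t)\|_{H^3}\le C\e,\qquad \|\na U(t)\|_{L^\infty}\le C\e\ka^{-1/6};
\end{equation}

(2) the inviscid damping estimate
\begin{equation}\label{s2}
\|(u_1)_{\neq}\|_{L^2}+\lan t\ran\|u_2\|_{L^2}+\|\theta_{\neq}\|_{L^2}\le C\e\lan t\ran^{-1/2}e^{-c\ka^{1/3}t};
\end{equation}

(3) the enhanced dissipation estimate, with $\Phi(t,y)=ty+\int_0^t(u_1)_0(\tau,y)\,d\tau$,
\begin{equation}\label{s3}
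\|U_{\neq}(t,x+\Phi(t,y),y)\|_{H^3}\le C\e\lan t\ran^{-1/2}e^{-c\ka^{1/3}t}.
\end{equation}
\end{theorem}

The exponent cannot be lowered, however smooth the data are.

\begin{theorem}\label{th2}
Let $\g>\frac12$, $\Lambda\ge1$, $M>1$ and $j\ge0$. There are $C,\ka_0>0$ such that, if $\ka\le\ka_0$ and $\max\{\nu,\mu\}\le\Lambda\ka$, then some smooth datum with
\[
\|U_{in}\|_{H^j}\le C\ka^{1/6}|\log\ka|^{1/2}
\]
produces a solution with $\sup_{x,y}\p_y\theta\ge M$ at time $t=\ka^{-1/3}$.
\end{theorem}

\begin{rmk}
Since $\p_y\rho=\g^2(\p_y\theta-1)$, the solution in Theorem \ref{th2} has heavy fluid above light fluid. Thus all data of size $\ka^\alpha$ in $H^N$ keep the flow close to the steady state in $W^{1,\infty}$, as $\ka\to0$, if $\alpha>\frac16$, and this fails if $\alpha<\frac16$. It is in this sense that the threshold equals $\frac16$. We make no claim about the solution after it has overturned, and a logarithmic gap remains between the two theorems.
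\end{rmk}

\begin{rmk}
The condition in \cite{RW} forces $\nu/\mu$ to lie in an interval determined by $\g$, whereas $\Lambda$ is arbitrary here. On the other hand, we use much more regularity. The proof works with $N=3400$, which we have not optimized, so it does not supersede \cite{RW} for rough data.
\end{rmk}

Let us explain why $\frac13$ can be passed. When a wave reaches its critical time, it creates a burst of vertical velocity. This burst acts on the rest of the solution through $u_2\p_yU$, where $\p_yU\sim\e t^{1/2}$. The natural energy has the weight $|\na|^{1/2}$, which costs another factor $t^{1/2}$. An estimate in absolute value therefore requires $\e t\ll1$ up to the dissipative time $\ka^{-1/3}$. But $u_2$ is essentially the material derivative of $\theta$, and $\theta$ is small both before and after the burst, because buoyancy returns the lifted fluid to its level. So the leading echo cancels. We exploit this through a change of unknown, after which only the condition $\e t^{1/2}\ll1$ remains, up to a logarithm.

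The change of unknown is of the type introduced by Alinhac \cite{Al}, and amounts to using the density as vertical coordinate. Such coordinates are used for the porous media equation in \cite{BCSW}, and the relation $u_2\approx\p_t\theta$ is used for the zero mode of a 3D problem in \cite{CZ}. We apply it to the linearization about a high order approximate solution, following Grenier \cite{Gr}; see also the quasi-linearization in \cite{NZ}. The approximate solution is built in a frame that follows the mean flow, as in \cite{BM,BBCD}. Our linear energy starts from the quadratic form of \cite{RW}, which is related to the symmetrization in \cite{BCD}, and uses bounded multipliers like those of \cite{BVW}.

\smallskip
{\bf Notations.} Constants $c,C$, and those implicit in $\ls$ and $\sim$, depend only on $\g$ and $\Lambda$. We always assume that $\ka$ is small in terms of these, and put $\ell=|\log\ka|$. We write $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ for the norm and scalar product of $L^2$, and $\bP$ for the Leray projection. The Fourier variable is $\zeta=(k,\xi)$, and $\int d\zeta=\sum_k\int d\xi$. We set $\zeta_t=(k,\xi-kt)$, so that the transform of $f(x+ty,y)$ at $\zeta$ is $\hat f(\zeta_t)$.

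\section{Sketch of the proof of Theorem \ref{th1}}

Let $c_0$ be the constant of Lemma \ref{lemQ} below, and put
\[
t_*=50c_0^{-1}\ka^{-1/3}\ell,\qquad T=1+\min\{t,t_*\}.
\]
Then $T\le\ka^{-1/2}$ and $\ka T^3\ls\ell^3$. The chain rule gives, for $j\ge3$,
\begin{equation}\label{comp}
\|f(x\pm\Phi(y),y)\|_{H^j}\le C_j\lan t\ran^j\|f\|_{H^j}\qquad\text{if }\|\Phi-ty\|_{H^j}\ls\lan t\ran .
\end{equation}
The proof rests on three propositions, stated under the hypotheses of Theorem \ref{th1}.

\begin{proposition}\label{pr1}
On $[0,t_*]$ there is $V=(v_1,v_2,\vth)$, with $\div v=0$ and $V(0)=U_{in}$, which solves \eqref{eq} with a right-hand side $R$ such that $\|R\|_{H^7}\ls\e\ka^{40}$. It has the form
\[
V=V_0(t,y)+\cV(t,x-ty-\varphi(t,y),y),\qquad \varphi=\int_0^t(v_1)_0\,d\tau,\qquad P_0\cV=0,
\]
where
\begin{equation}\label{Vb}
\|V_0\|_{H^{10}}\ls\e,\qquad \|\cV\|_{H^{10}}+T\|\cV_2\|_{H^{10}}\ls\e T^{-1/2}e^{-c_0\ka^{1/3}t}.
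\end{equation}
\end{proposition}

\begin{proposition}\label{pr2}
For $0\le t\le t_*$ we have $\|U-V\|_{H^3}\le\e\ka^{29}$.
\end{proposition}

\begin{proposition}\label{pr3}
Assume that $\|U_0(t_*)\|_{H^3}\ls\e$ and $\|U_{\neq}(t_*)\|_{H^3}\le2\e\ka^{29}$. Then for $t\ge t_*$,
\[
\|U_0\|_{H^3}\ls\e,\qquad \|U_{\neq}\|_{H^3}\ls\e\ka^{21}e^{-c\ka^{1/3}(t-t_*)}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th1}]
Since $e^{-c_0\ka^{1/3}t_*}=\ka^{50}$, Propositions \ref{pr1} and \ref{pr2} and \eqref{comp} give the hypotheses of Proposition \ref{pr3}. Hence $\|U_0\|_{H^3}\ls\e$ for all $t$.

Let $\tilde U=(U-V)_{\neq}$ for $t\le t_*$ and $\tilde U=U_{\neq}$ for $t>t_*$. If $c_1$ is small, then $e^{-2c_1\ka^{1/3}t_*}\ge\ka$ and
\[
\|\tilde U\|_{H^3}\ls\e\ka^{20}e^{-2c_1\ka^{1/3}t}\ls\e\lan t\ran^{-5}e^{-c_1\ka^{1/3}t}.
\]
By \eqref{comp}, $\tilde U$ satisfies \eqref{s2} and \eqref{s3}. So does $V_{\neq}$ on $[0,t_*]$, by \eqref{Vb} and because $\|\Phi-ty-\varphi\|_{H^3}\le t_*\e\ka^{29}\le1$. Finally, \eqref{s3} gives $\|\na U_{\neq}\|_{L^\infty}\ls\e\lan t\ran^{1/2}e^{-c\ka^{1/3}t}\ls\e\ka^{-1/6}$.
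\end{proof}

\section{Properties of the multiplier $\bH$}

In Fourier variables $\p_t+y\p_x$ becomes $\p_t-k\p_\xi$, which we denote by a dot in this section. For $k\neq0$ put
\[
s=-\frac\xi k,\qquad g=\frac1{\lan s\ran}=\frac{|k|}{|\zeta|},\qquad \lambda=(\ka k^2)^{1/3},\qquad m=\frac{\lambda}{1+\lambda^2\lan s\ran^2}.
\]
Then $\dot s=1$, $\ka|\zeta|^2=\lambda^3\lan s\ran^2$, and
\begin{equation}\label{lam}
m\le g,\qquad \int_\R m\,ds\le\pi,\qquad \lambda\le m+\ka|\zeta|^2 .
\end{equation}
For $0\le\beta\le1$ let
\[
q_\beta=|\hat u|^2+\g^2|\hat\theta|^2+\beta\Re(\hat u_1\bar{\hat\theta}).
\]
Since $\g>\frac12$, we have $q_\beta\sim|\hat U|^2$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With a large constant $C_0$, define
\[
Q=e^{-\mathcal M}|\zeta|\,q_{\chi(\lambda\lan s\ran)},\qquad \mathcal M=C_0\int_0^s(g^2+m)\,ds' .
\]
As $\mathcal M$ is bounded, $Q\sim|\zeta||\hat U|^2$.

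\begin{lemma}\label{lemQ}
There are $C_0,c_0>0$ such that, for $k\ne0$, solutions of the linearization of \eqref{eq} at $U=0$ satisfy
\begin{equation}\label{Qdot}
\dot Q\le-4c_0(\lambda+\ka|\zeta|^2)Q,\qquad
\big|(|\zeta|q_1)^{\textstyle\cdot}\big|\ls(g^2+\ka|\zeta|^2)|\zeta|q_1 .
\end{equation}
\end{lemma}

\begin{proof}
We drop the hats. Incompressibility gives $u_1=su_2$ and $\Re(u_1\bar u_2)=sg^2|u|^2$. Also $|\zeta|^{\textstyle\cdot}=sg^2|\zeta|$. Eliminating the pressure, we find
\begin{gather*}
\dot u_1=-sg^2(u_1+\g^2\theta)+g^2u_2-\nu|\zeta|^2u_1,\qquad \dot\theta=u_2-\mu|\zeta|^2\theta,\\
(|u|^2)^{\textstyle\cdot}=-2sg^2|u|^2-2\g^2\Re(u_2\bar\theta)-2\nu|\zeta|^2|u|^2 .
\end{gather*}
Therefore
\begin{align}\label{id}
|\zeta|^{-1}(|\zeta|q_\beta)^{\textstyle\cdot}={}&-(1-\beta)sg^2(|u|^2-\g^2|\theta|^2)+\beta g^2\Re(u_2\bar\theta)\\
&+\big(\dot\beta-(\nu+\mu)|\zeta|^2\beta\big)\Re(u_1\bar\theta)-2|\zeta|^2(\nu|u|^2+\mu\g^2|\theta|^2).\nonumber
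\end{align}
The choice $\beta=1$ gives the second inequality.

Now take $\beta=\chi(\lambda\lan s\ran)$. On the support of $\beta$ we have $\lambda\lan s\ran\le2$, so $|\dot\beta|+(\nu+\mu)|\zeta|^2\ls\lambda\ls m$. On the support of $1-\beta$ we have $\lambda\lan s\ran\ge1$. Comparing $\lambda\lan s\ran$ with any $K\ge1$, we get there
\[
g\le K^{-3}\ka|\zeta|^2+(1+K^2)m .
\]
With $K$ large, \eqref{id} is therefore at most $[C(g^2+m)-\frac12\ka|\zeta|^2]q_\beta$. Choose $C_0=C+1$ and use \eqref{lam}.
\end{proof}

If the linearized system has a right-hand side $F$, Duhamel's formula gives for $k\neq0$
\begin{equation}\label{Duh}
|\zeta_t|^{\frac12}|\hat U(t,\zeta_t)|\ls e^{-2c_0\ka^{1/3}t}|\zeta|^{\frac12}|\hat U_{in}(\zeta)|
+\int_0^te^{-2c_0\ka^{1/3}(t-\tau)}|\zeta_\tau|^{\frac12}|\hat F(\tau,\zeta_\tau)|\,d\tau .
\end{equation}

We next modify $Q$ so that it gains half a derivative in $x$ and varies slowly in $k$. For a small constant $\eta>0$ let $\chi_T=\chi(|\eta s/T|^\eta)$, and set
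\[
Q_T=\begin{cases}\chi_T\,e^{-\ell^{-1}\operatorname{arsinh}s}\,Q+(1-\chi_T)|\zeta|q_0,&k\neq0,\\
(T^2+\xi^2)^{1/2}q_0,&k=0.\end{cases}
\]
On the support of $\chi_T$ we have $|s|\le\ka^{-1}$ for small $\ka$, so the exponential factor lies in $[e^{-2},e^2]$.

Replace $\hat u_1$ by $(\bP\hat u)_1$ in the cross term, and write $Q_T=\bH\hat U\cdot\bar{\hat U}$ with a real symmetric matrix $\bH(t,\zeta)$. We also use $\bH$ for the corresponding Fourier multiplier. We have $|\bH|\ls T+|\zeta|$, and $|\bH|\ls|\zeta|$ if $k\neq0$. If $W=(w,h)$ and $\div w=0$, then the first two components of $\bH W$ are divergence free as well. For such $W$ put
\begin{align*}
\cE&=\lan\bH W,W\ran\sim\||\na|^{\frac12}W\|^2+T\|W_0\|^2,\\
\cG&=\ell^{-1}\||\p_x|^{\frac12}W\|^2+\ka\||\na|^{\frac32}W\|^2+\ka^{\frac13}\lan\bH W_{\neq},W_{\neq}\ran .
\end{align*}

\begin{lemma}\label{lemE}
One can fix $\eta$ so that, if $(\p_t+y\p_x+\cL)W+(\na p,0)=I$ and $\div w=0$, then
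\begin{equation}\label{En}
\frac{d}{dt}\cE+c\,\cG\le\frac{\cE}{T}+2\lan I,\bH W\ran .
\end{equation}
\end{lemma}

\begin{proof}
The pressure is orthogonal to $\bH W$, so it suffices to bound $\dot Q_T$ when $I=0$. For $k=0$ the system reduces to heat equations, and $\dot Q_T\le(T^{-1}-2\ka\xi^2)Q_T$.

Let $k\neq0$. We use \eqref{Qdot} and $(\operatorname{arsinh}s)^{\textstyle\cdot}=g$ for the first term of $Q_T$. For the second, \eqref{id} gives $(|\zeta|q_0)^{\textstyle\cdot}\le(g-2\ka|\zeta|^2)|\zeta|q_0$. On the support of $1-\chi_T$ we have $m\le g\le\eta/T$ and $|\dot\chi_T|\ls\eta/T$. With \eqref{lam}, this yields
\[
\dot Q_T\le-c\,(\lambda+\ka|\zeta|^2+g/\ell)\,Q_T+C\eta T^{-1}Q_T,
\]
where $C$ does not depend on $\eta$. Take $\eta\le1/C$ and note that $gQ_T\sim|k||\hat W|^2$.
\end{proof}

We shall use two scales of norms,
\[
\|f\|_{x,d}=\|\lan k\ran^d\hat f\|,\qquad \|f\|_{T,d}=\|(T+|\zeta|)^d\hat f\| .
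\]
We write $a=\cO(\delta)$ if $\|\p_x^i\p_y^ja\|_{L^\infty}\ls\delta T^j$ for $i+j\le4$. By the Leibniz rule, duality and interpolation, multiplication by such a function has norm $\ls\delta$ on both scales for $|d|\le2$.

\begin{lemma}\label{lemC}
We have
\begin{equation}\label{com}
\|[\bH,a]\|_{L^2\to L^2}\ls\sum_{i\le2}\|\p_x^i(T\p_xa,\p_ya)\|_{L^\infty}.
\end{equation}
If $T\p_xa$ and $\p_ya$ are $\cO(\delta)$, then $[\bH,a]$ has norm $\ls\delta$ on both scales for $|d|\le1$.
\end{lemma}

\begin{proof}
For real $|k|\ge1$ write $\bH=|\zeta|G(k,s)$. The matrix $G$ equals $\operatorname{diag}(1,1,\g^2)$ off the support of $\chi_T$. On that support it is formed by sums, products and exponentials from $\chi_T$, $\chi(\lambda\lan s\ran)$, $\mathcal M$, $\ell^{-1}\operatorname{arsinh}s$, $g^2$ and $sg^2$. There each of these functions, and hence $G$, satisfies
\[
|f|+\lan s\ran|\p_sf|+|k\p_kf|\ls1,\qquad \int\big(|\p_sf|+\lan s\ran|\p_s^2f|\big)\,ds\ls1 .
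\]
Let $\bH_k=\bH(t,k,\cdot)$. It follows that, for all $k\in\mathbb Z$,
\begin{equation}\label{sym}
\|\p_\xi\bH_k\|_{L^\infty}+\|\p_\xi^2\bH_k\|_{L^1}\ls1,\qquad \|\bH_{k+1}-\bH_k\|_{L^\infty}\ls T .
\end{equation}
Indeed, at fixed $\xi$ we have $|\p_k\bH|\ls\lan s\ran\ls T$ on the support of $\chi_T$, and $|\p_k\bH|\ls1$ off it. The difference $\bH_{\pm1}-\bH_0$ is $O(T)$ trivially if $|\xi|\le CT$. For larger $|\xi|$ it is a constant matrix times $\lan\xi\ran-(T^2+\xi^2)^{1/2}$.

Calder\'on's theorem \cite{Ca} states that $\|[|D|,b]\|_{L^2(\R)\to L^2(\R)}\le C\|b'\|_{L^\infty}$, where $D=-i\p_y$. Conjugation by $e^{i\sigma y}$ gives the same bound for $|D-\sigma|$. Now $\bH_k(\xi)$ differs from
\[
\frac12\int(|\xi-\sigma|-|\sigma|)\bH_k''(\sigma)\,d\sigma
\]
by an affine function with bounded slope. Hence $\|[\bH_k,b]\|_{L^2\to L^2}\ls\|b'\|_{L^\infty}$.

Expand $a=\sum_ja_j(y)e^{ijx}$. The commutator $[\bH,a]$ maps the mode $k$ to the mode $k+j$ by the operator
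\[
(\bH_{k+j}-\bH_k)a_j+[\bH_k,a_j],
\]
whose norm is $\ls|j|T\|a_j\|_{L^\infty}+\|a_j'\|_{L^\infty}$. Summing over $j$ proves \eqref{com}. The case $d=1$ follows from $\na[\bH,a]=[\bH,\na a]+[\bH,a]\na$. The case $d=-1$ follows by duality, and the remaining ones by interpolation.
\end{proof}

\section{Approximate solution on the time scale $t\le t_*$}

\begin{proof}[Proof of Proposition \ref{pr1}]
Let $\bar u,\bar\theta$ be the zero modes of $u_1,\theta$, let $\varphi=\int_0^t\bar u\,d\tau$, and let $X=x-ty-\varphi$. Denote by $\Omega,\Psi,\Theta$ the nonzero modes of the vorticity, the stream function and $\theta$, as functions of $(t,X,y)$. Put
\[
\p_y^\varphi=\p_y-(t+\varphi')\p_X,\qquad \Delta_\varphi=\p_X^2+(\p_y^\varphi)^2,\qquad \Delta_L=\p_X^2+(\p_y-t\p_X)^2,
\]
and $\{f,h\}=\p_Xf\,\p_yh-\p_yf\,\p_Xh$. For $Z=(\Omega,\Theta,\Psi,\bar u,\bar\theta)$, system \eqref{eq} reads
\begin{equation}\label{Z}
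\begin{aligned}
\p_t\Omega-\nu\Delta_L\Omega+\g^2\p_X\Theta&=\cN_1:=\nu(\Delta_\varphi-\Delta_L)\Omega+\bar u''\p_X\Psi-\{\Psi,\Omega\}_{\neq},\\
\p_t\Theta-\mu\Delta_L\Theta-\p_X\Psi&=\cN_2:=\mu(\Delta_\varphi-\Delta_L)\Theta-\bar\theta'\p_X\Psi-\{\Psi,\Theta\}_{\neq},\\
\Delta_L\Psi-\Omega&=\cN_3:=-(\Delta_\varphi-\Delta_L)\Psi,\\
\p_t\bar u-\nu\bar u''&=\cN_4:=\p_yP_0(\p_X\Psi\,\p_y^\varphi\Psi),\\
\p_t\bar\theta-\mu\bar\theta''&=\cN_5:=-\p_yP_0(\p_X\Psi\,\Theta).
\end{aligned}
\end{equation}
With $E=e^{c_0\ka^{1/3}t}$ and suprema over $[0,t_*]$, define
\begin{align*}
\|Z\|_j&=\sup\Big[E\big(T^{-\frac12}\|\Omega\|_{H^j}+T^{\frac12}\|\Theta\|_{H^j}+T^{\frac32}\|\Psi\|_{H^j}\big)+\|(\bar u,\bar\theta)\|_{H^j}\Big],\\
|\cN|_j&=\sup\Big[E\big(T^{\frac12}\|\cN_1\|_{H^j}+T^{\frac32}\|\cN_2\|_{H^j}+T^{-\frac12}\|\cN_3\|_{H^j}\big)+T\|(\cN_4,\cN_5)\|_{H^j}\Big].
\end{align*}

First regard $\cN$ as given. Substitute $\Psi=\Delta_L^{-1}(\Omega+\cN_3)$. The first two equations become the vorticity form of the linearized system, with forces $\cN_1$ and $\cN_2+\p_X\Delta_L^{-1}\cN_3$. For $k\neq0$ we have $T\lan\zeta\ran^{-1}\ls|\zeta_t|\ls T\lan\zeta\ran$. So $\Delta_L^{-1}$ gains $T^{-2}$ at the cost of two derivatives, and \eqref{Duh} bounds $T^{-1/2}\Omega$ and $T^{1/2}\Theta$ at the cost of one. The last two equations are heat equations. Since $\int_0^{t_*}T^{-1}dt\ls\ell$, we obtain
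\begin{equation}\label{lin}
\|Z\|_j\ls\|U_{in}\|_{H^{j+6}}+\ell\,|\cN|_{j+6}.
\end{equation}

Next, $\cN(Z)$ is a sum of quadratic and cubic terms in $Z$, because
\[
\Delta_\varphi-\Delta_L=-2\varphi'\p_X(\p_y-t\p_X)+(\varphi')^2\p_X^2-\varphi''\p_X .
\]
As $\|\varphi\|_{H^j}\le T\|Z\|_j$, this operator costs a factor $T^2$ and two derivatives. Each term in $\cN_1,\cN_2,\cN_3$ contains a nonzero mode, which supplies the factor $E^{-1}$. Counting powers of $T$, the two viscous terms contribute a factor $\ka T^3\ls\ell^3$ to $|\cN|_j$, and every other term contributes a bounded factor. Since $H^j$ is an algebra for $j\ge2$,
\begin{equation}\label{nl}
|\cN(Z)-\cN(Z')|_j\ls\ell^3(\|Z\|_{j+2}+\|Z'\|_{j+2})\|Z-Z'\|_{j+2}
\end{equation}
whenever $\|Z\|_{j+2},\|Z'\|_{j+2}\le1$.

Let $Z^0=0$, and let $Z^{n+1}$ solve \eqref{Z} with right-hand side $\cN(Z^n)$ and the data given by $U_{in}$. By \eqref{lin}, \eqref{nl} and induction,
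\[
\|Z^{n+1}-Z^n\|_{N-8(n+1)}\le C_n\e(\e\ell^4)^n,\qquad\text{and}\qquad \e\ell^4\le\ka^{1/7}.
\]
Take $N=3400$ and $Z=Z^{420}$. Then $\|Z\|_{40}\ls\e$, and $Z$ solves \eqref{Z} up to an error whose norm $|\cdot|_{38}$ is $\ls\e\ka^{60}$.

It remains to make the third equation exact. The operator $\Delta_\varphi$ is conjugate to $\Delta$ by the change of variables, and $\Delta^{-1}$ is bounded on nonzero modes. So by \eqref{comp}, $\tilde\Psi=\Delta_\varphi^{-1}\Omega$ satisfies
\[
\|\tilde\Psi-\Psi\|_{H^{12}}\ls T^{24}\|\Omega-\Delta_\varphi\Psi\|_{H^{12}}\ls\e\ka^{47}E^{-1}.
\]
Set $V_0=(\bar u,0,\bar\theta)$ and $\cV=(-\p_y^\varphi\tilde\Psi,\p_X\tilde\Psi,\Theta)$. Then \eqref{Vb} holds, $\div v=0$ and $V(0)=U_{in}$. With $\tilde\Psi$ in place of $\Psi$, the four evolution equations hold up to errors $\ls T\e\ka^{47}$ in $H^{10}$. Return to the variables $(x,y)$ by \eqref{comp}, and apply $\na^\perp\Delta^{-1}$ to the error in the vorticity equation. This gives $\|R\|_{H^7}\ls T^8\e\ka^{47}\le\e\ka^{40}$.
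\end{proof}

\section{Energy estimate on the time scale $t\le t_*$}

Put $\cD=\p_t+y\p_x+v\cdot\na$. The difference $Y=U-V=(r_1,r_2,\sigma)$ vanishes at $t=0$ and solves
\begin{equation}\label{Y}
(\cD+\cL)Y+r\cdot\na V+(\na p,0)=F,\qquad \div r=0,
\end{equation}
with $F=-r\cdot\na Y-R$. Since $Y$ will be smaller than a high power of $\ka$, we can afford to lose powers of $\ka$. In particular, the following crude bound suffices for higher derivatives.

\begin{lemma}\label{lemP}
If \eqref{Y} holds for some $F$ and some $V$ with $\|V\|_{H^3}\le\ka^{-1}$, then
\[
\frac d{dt}\|Y\|_{H^3}^2+\|Y\|_{H^3}^2\ls\ka^{-15}\|Y\|^2+\ka^{-1}\|F\|_{H^2}^2 .
\]
\end{lemma}

\begin{proof}
We have $\|v\cdot\na Y+r\cdot\na V\|_{H^2}\ls\ka^{-1}\|Y\|_{H^3}$. The $H^3$ energy estimate gives
\[
\frac d{dt}\|Y\|_{H^3}^2+2\ka\|Y\|_{H^4}^2\le C\|Y\|_{H^3}^2+C\big(\ka^{-1}\|Y\|_{H^3}+\|F\|_{H^2}\big)\|Y\|_{H^4}.
\]
Now use Young's inequality and $\|Y\|_{H^3}\le\|Y\|_{H^4}^{3/4}\|Y\|^{1/4}$.
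\end{proof}

Let $\delta=\delta(t)=\e+\e T^{1/2}e^{-c_0\ka^{1/3}t}$. On $[0,t_*]$ we have
\begin{equation}\label{del}
\delta\,(1+\ka T^3)\ls\e\ka^{-1/6},
\end{equation}
and Proposition \ref{pr1} gives
\begin{equation}\label{coef}
\p_yV=\cO(\delta),\quad \p_xV,\ \p_yv_2=\cO(\delta/T),\quad \p_xv_2=\cO(\delta/T^2),\quad \na^2V=\cO(\delta T).
\end{equation}
The dangerous part of $r\cdot\na V$ is $r_2\p_y(v_1,0,\vth)$. To remove it, set
\[
a=1-\p_y\vth,\qquad b=\p_yv_1-\p_xv_2,
\]
and define the good unknown $W=(w,h)$ by
\begin{equation}\label{good}
h=\frac\sigma a,\qquad w=\bP(r+bh\,e_1)=r+bh\,e_1-\na\phi,\qquad \phi=\Delta^{-1}\p_x(bh).
\end{equation}
Note that $a^{-1}=\cO(1)$ and $b=\cO(\delta)$. Hence, on both scales and for $|d|\le2$, the norm of $Y$ is $\ls$ that of $W$, and the norm of $\na\phi$ is $\ls\delta$ times that of $h$. Let $\cE$ and $\cG$ be the functionals of $W$ defined in Section 3.

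\begin{proposition}\label{prW}
If $\e\ka^{-1/6}\ell$ is small enough, then on $[0,t_*]$
\[
\frac d{dt}\cE\le\frac2T\,\cE+CT\|F\|_{H^1}\cE^{1/2}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the equation for $W$.}
Differentiate the equation for $\vth$ in $y$, and take the curl of the equation for $v$. By \eqref{coef},
\begin{align*}
(\cD-\mu\Delta)a&=(1+\p_yv_1)\p_x\vth-a\,\p_yv_2-\p_yR_3=\cO(\delta/T),\\
(\cD-\nu\Delta)b&=\g^2\p_x\vth+\p_yR_1-\p_xR_2=\cO(\delta/T).
\end{align*}
The last component of \eqref{Y} is $(\cD-\mu\Delta)\sigma-ar_2+r_1\p_x\vth=F_3$. Dividing by $a$, we get
\begin{equation}\label{h}
(\cD-\mu\Delta)h-r_2=S:=a^{-1}\big[F_3-r_1\p_x\vth-h(\cD-\mu\Delta)a+2\mu\na a\cdot\na h\big].
\end{equation}
Consequently
\begin{equation}\label{bh}
(\cD-\nu\Delta)(bh)=br_2+bS+h(\cD-\nu\Delta)b+(\mu-\nu)b\Delta h-2\nu\na b\cdot\na h .
\end{equation}
By \eqref{coef}, the first two components of \eqref{Y} read
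\begin{equation}\label{r}
(\cD-\nu\Delta)r+r_2e_1+\g^2\sigma e_2+\na p=-br_2e_1+\cO(\delta/T)\,r+(F_1,F_2).
\end{equation}
When we add $e_1$ times \eqref{bh} to \eqref{r}, \emph{the terms $br_2$ cancel}. Finally, we use $\sigma=h-h\p_y\vth$, $r_2=w_2+\p_y\phi$, and
\[
\cD\na\phi=\na\cD\phi-(1+\p_yv_1)\p_x\phi\,e_2+\cO(\delta/T)\na\phi .
\]
With a new pressure $p'$, the result is
\[
(\p_t+y\p_x+\cL)W+(\na p',0)=-v\cdot\na W+I_1+I_2+I_3+I_4+I_5,
\]
where
\begin{align*}
I_1&=\cO(\delta/T)\,(r,h,\na\phi),&
I_2&=\big(0,\ \g^2h\,\p_y\vth+(1+\p_yv_1)\p_x\phi,\ 0\big),\\
I_3&=(-\p_y\phi,\ 0,\ \p_y\phi),&
I_4&=\ka\,\cO(\delta T)\na h+\ka\,\cO(\delta)\Delta h,\qquad I_5=\cO(1)F.
\end{align*}
The symbols $\cO$ here stand for matrices of coefficients.

\textbf{Step 2: the error terms.}
We apply Lemma \ref{lemE}. Put $\mathcal B=\|W\|_{x,1/2}^2+T^{-1}\|W\|_{T,1/2}^2$. Since $\cE$ controls $T\|W_0\|^2$,
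\begin{equation}\label{Bb}
\|W\|^2\le\mathcal B\ls\||\p_x|^{\frac12}W\|^2+\cE/T\le\ell\,\cG+\cE/T .
\end{equation}

The operator $v\cdot\na$ is skew-adjoint, so
\[
2\lan v\cdot\na W,\bH W\ran=\lan[\bH,v_1]\p_xW,W\ran+\lan[\bH,v_2]\p_yW,W\ran .
\]
By \eqref{coef} and Lemma \ref{lemC}, $[\bH,v_1]$ has norm $\ls\delta$ for $\|\cdot\|_{x,-1/2}$, and $[\bH,v_2]$ has norm $\ls\delta/T$ for $\|\cdot\|_{T,-1/2}$. Hence $|\lan v\cdot\na W,\bH W\ran|\ls\delta\mathcal B$.

Since $|\bH|\ls T+|\zeta|$, we have
\[
|\lan I_1,\bH W\ran|\ls\|I_1\|_{T,1/2}\|W\|_{T,1/2}\ls\delta\mathcal B .
\]

The velocity part of $\bH W$ is divergence free. Its second component therefore vanishes for $k=0$, and is bounded by $|k||\zeta|^{-1}|\bH\hat W|\ls|k||\hat W|$ for $k\ne0$. Thus
\[
|\lan I_2,\bH W\ran|\ls\|I_2\|_{x,1/2}\|W\|_{x,1/2}\ls\delta\mathcal B .
\]

The function $\phi$ has no zero mode, and $|\zeta||\widehat{\p_y\phi}|\le|k||\widehat{bh}|$. So
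\[
|\lan I_3,\bH W\ran|\le\|\bH I_3\|_{x,-1/2}\|W\|_{x,1/2}\ls\|bh\|_{x,1/2}\|W\|_{x,1/2}\ls\delta\mathcal B .
\]

For the viscous errors,
\[
|\lan I_4,\bH W\ran|\ls\|I_4\|_{T,-1/2}\|W\|_{T,3/2}\ls\ka\delta\|W\|_{T,3/2}^2\ls\delta\,\cG+\delta\ka T^3\mathcal B .
\]

Lastly, $|\lan I_5,\bH W\ran|\ls\|F\|_{T,1/2}\|W\|_{T,1/2}\ls T\|F\|_{H^1}\cE^{1/2}$.

By \eqref{del} and \eqref{Bb}, all contributions except that of $I_5$ sum to at most $C\e\ka^{-1/6}(\ell\,\cG+\cE/T)$. This is at most $c\,\cG+\cE/T$ under our hypothesis, and \eqref{En} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr2}]
By \eqref{Vb} and \eqref{comp}, $\|V\|_{H^3}\ls\e\ka^{-5/6}$, so Lemma \ref{lemP} applies. Let $\cF=\cE+\ka^{16}\|Y\|_{H^3}^2$. Since $\|Y\|^2\ls\cE$ and $\ka\ll1/T$, Proposition \ref{prW} and Lemma \ref{lemP} give
\[
\frac d{dt}\cF\le\frac3T\,\cF+CT\|F\|_{H^2}\cF^{1/2}+\|F\|_{H^2}^2,\qquad \cF(0)=0 .
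\]
As long as $\cF\le\e^2\ka^{74}$, we have $\|Y\|_{H^3}\le\e\ka^{29}$ and
\[
\|F\|_{H^2}\ls\|Y\|_{H^3}^2+\|R\|_{H^2}\ls\e\ka^{40}.
\]
Then $\frac d{dt}(T^{-3}\cF)\ls T^{-2}\e^2\ka^{77}$, whence $\cF\ls T^3\e^2\ka^{77}\le\e^2\ka^{75}$. For small $\ka$ this improves the assumed bound, which therefore holds on $[0,t_*]$.
\end{proof}

\section{Energy estimate on the long time scale $t\ge t_*$}

\begin{proof}[Proof of Proposition \ref{pr3}]
Now $T=1+t_*$ is constant, and no change of unknown is needed. Let $W=(w,h)=U_{\neq}$ and $\bar u=(u_1)_0$. Then $W$ solves \eqref{Y} with $V=U_0$ and $F=-(w\cdot\na W)_{\neq}$, that is,
\[
(\p_t+y\p_x+\cL)W+(\na p,0)=-\bar u\,\p_xW-w_2\,\p_yU_0+F .
\]
We argue on a time interval on which $\|U_0\|_{H^3}\le\ka^{1/7}$ and
\[
\cF:=\cE+\ka^{16}\|W\|_{H^3}^2\le\ka^{50}.
\]
Both bounds hold strictly at $t_*$, because $|\bH|\ls|\zeta|$ on nonzero modes gives $\cF(t_*)\ls\e^2\ka^{58}$.

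The operator $[\bH,\bar u]$ commutes with $\p_x$, so \eqref{com} gives
\[
|\lan\bar u\,\p_xW,\bH W\ran|\ls\|\bar u'\|_{L^\infty}\||\p_x|^{\frac12}W\|^2 .
\]
Since $\na w_2=(\p_xw_2,-\p_xw_1)$, we also have
\[
|\lan w_2\p_yU_0,\bH W\ran|\ls\|\na(w_2\p_yU_0)\|_{x,-1/2}\|W\|_{x,1/2}\ls\|\p_yU_0\|_{W^{1,\infty}}\||\p_x|^{\frac12}W\|^2 .
\]
Both terms are $\ls\ka^{1/7}\ell\,\cG$ and are absorbed in \eqref{En}. So is $\cE/T$, because $T\ka^{1/3}\gtrsim\ell$. Moreover $|\lan F,\bH W\ran|+\|F\|_{H^2}^2\ls\|W\|_{H^3}^3$. Adding $\ka^{16}$ times Lemma \ref{lemP}, we obtain
\[
\frac d{dt}\cF\le-4c\ka^{1/3}\cF+C\ka^{-24}\cF^{3/2}\le-2c\ka^{1/3}\cF .
\]
Hence $\|W\|_{H^3}\ls\e\ka^{21}e^{-c\ka^{1/3}(t-t_*)}$.

The zero modes of $u_1$ and $\theta$ solve heat equations with forces $-\p_yP_0(w_2w_1)$ and $-\p_yP_0(w_2h)$. Therefore
\[
\frac d{dt}\|U_0\|_{H^3}^2\ls\ka^{-1}\|W\|_{H^3}^4,
\]
and so $\|U_0\|_{H^3}\ls\e$. Both assumed bounds are thus improved, and they hold for all $t\ge t_*$.
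\end{proof}

\section{Proof of Theorem \ref{th2}}

We take a single sheared wave with a wide envelope, and show that it follows the linear dynamics until it has overturned. The nonlinear terms are controlled in an analytic norm with decreasing radius.

Let $t_1=\ka^{-1/3}$, $A=M+2$ and $L=K\ell$, where $K\ge1$ will be large in terms of $A$. The implicit constants do not depend on $A$ or $K$. Below, $0\le t\le t_1$ and $T=1+t$, and hats denote transforms in the moving frame. Thus $\hat U(t,\zeta)$ is the transform of $U(t,x+ty,y)$.

\textbf{Step 1: the data.}
Fix a real function $\psi$ with $\psi(0)=1$ and $\hat\psi\in C_c^\infty(-1,1)$. Let $U^{lin}$ solve the linearized system with the final data
\[
u^{lin}(t_1)=0,\qquad \theta^{lin}(t_1)=-A\,t_1^{-1}\psi(y/L)\sin(x-t_1y).
\]
Then $\p_y\theta^{lin}(t_1,0,0)=A$. Take $U_{in}=U^{lin}(0)$. For $|k|=1$ and $|\xi|\le1$ we have $\int_0^{t_1}\ka|\zeta_t|^2dt\ls1$. The second inequality in \eqref{Qdot} therefore gives
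\[
|\hat U_{in}|\ls t_1^{1/2}|\hat U^{lin}(t_1)|\ls A\ka^{1/6}L\,|\hat\psi(L\xi)|\,\mathbf 1_{|k|=1}.
\]
In particular $\|U_{in}\|_{H^j}\le C_jA\ka^{1/6}(K\ell)^{1/2}$, as required.

\textbf{Step 2: an analytic bound.}
Let $\Gamma=K^{1/2}(1+t_1)^{1/2}$. Put $\Gamma_k=T^{1/2}$ for $k\neq0$ and $\Gamma_0=\Gamma$. Define
\[
f=(T/|\zeta_t|)^{1/2}Q^{1/2}\quad(k\neq0),\qquad f=\Gamma|\hat U|\quad(k=0),
\]
where $Q$ is evaluated at the frequency $\zeta_t$. Then $f\sim\Gamma_k|\hat U|$.

With $s=t-\xi/k$, we have
\[
\p_t\log(T/|\zeta_t|)=T^{-1}-sg^2\ls T^{-2}+|\xi|/T .
\]
This is trivial if $t\le3$ or $|\xi|\ge T/2$. Otherwise it follows from $s\ge T/4$ and $|T-s|\le1+|\xi|$. So Lemma \ref{lemQ} gives, with $\cN=u\cdot\na U$,
\begin{equation}\label{fdot}
\p_tf\le C(T^{-2}+|\xi|/T)f+C\Gamma_k|\hat\cN| .
\end{equation}

Let $n(\zeta)=1+|k|+L|\xi|$, which is subadditive. The transform $\hat\cN(\zeta)$ is an integral over $\zeta'+\zeta''=\zeta$ of the products $(\hat u(\zeta')\cdot\zeta''_t)\,\hat U(\zeta'')$. If $k'=0$, then $\hat u(\zeta')\cdot\zeta_t''=\hat u_1(\zeta')k''$, which vanishes unless $k\neq0$. If $k'\neq0$, then incompressibility gives
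\[
|\hat u(\zeta')\cdot\zeta_t''|=|\hat u(\zeta')|\frac{|k'\xi''-k''\xi'|}{|\zeta'_t|}\le\frac2L\,|\hat u(\zeta')|\,n(\zeta')\,n(\zeta'').
\]
Since $T^{1/2}\le\Gamma_k\le\Gamma$, we conclude that
\begin{equation}\label{Nb}
\Gamma_k|\hat\cN|\ls\Xi(t)\,(nf)*(nf),\qquad \Xi=\frac1\Gamma+\frac{\Gamma}{LT},\qquad \int_0^{t_1}\Xi\,dt\ls\ka^{-1/6}K^{-1/2}.
\end{equation}

Let $J_i=\int n^ie^{\varrho(t)n}f\,d\zeta$, where $\varrho(0)=2$. By Step 1, $J_1(0)\le C_1A\ka^{1/6}$. While $\varrho\ge1$, \eqref{fdot} and \eqref{Nb} give
\[
J_1'\le C_2T^{-2}J_1+\Big(\varrho'+\frac{C_2}{LT}+C_2\Xi J_1\Big)J_2 .
\]
Set $\bar J=2e^{C_2}C_1A\ka^{1/6}$ and choose $\varrho'=-C_2/(LT)-C_2\Xi\bar J$. The total decrease of $\varrho$ on $[0,t_1]$ is $\ls K^{-1}+AK^{-1/2}$, which is at most $1$ for large $K$. As long as $J_1\le\bar J$, the inequality gives $J_1\le\bar J/2$. Hence $J_1\ls A\ka^{1/6}$ on $[0,t_1]$.

\textbf{Step 3: comparison with the linear solution.}
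We apply \eqref{Duh} to $U-U^{lin}$. Using $|\zeta_t|\ls Tn$, \eqref{Nb} and $n\le e^{\varrho n}$, we find
\begin{align*}
\int_{k\neq0}|\zeta_{t_1}|\,|\hat U-\hat U^{lin}|(t_1)\,d\zeta
&\ls t_1^{1/2}\int_0^{t_1}\!\!\int_{k\neq0}n\,T^{1/2}|\hat\cN|\,d\zeta\,dt\\
&\ls t_1^{1/2}\int_0^{t_1}\Xi J_1^2\,dt\ls A^2K^{-1/2}.
\end{align*}
For the zero mode,
\[
\int|\xi||\hat U(t_1,0,\xi)|\,d\xi\le J_1/\Gamma\ls AK^{-1/2}.
\]
To justify Steps 2 and 3, one first truncates the nonlinear term to a ball in $\zeta$, so that $J_1$ and $J_2$ are finite. The estimates are uniform in the radius of the ball. These Galerkin approximations converge to $U$, and the two bounds above pass to the limit by Fatou's lemma.

For large $K$ we obtain $\|\na(U-U^{lin})(t_1)\|_{L^\infty}\le2$. Hence $\p_y\theta(t_1,0,0)\ge A-2=M$. \qed

\end{document}
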